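\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amscd}

\theoremstyle{plain}
\newtheorem{introThm}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ntn}[Thm]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\MM}{\mathrm{Max}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lc}{\mathrm{Lc}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Hc}{\check{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cc}{\mathfrak{c}}

\begin{document}

\title{Banach Algebras and Integral Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

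\begin{abstract}
We determine which integral cohomology groups of the maximal ideal space of a commutative Banach algebra $A$ have a description in terms of the underlying ring, a problem that goes back to J.~L.\ Taylor. We prove that the cycle map
\[
H^s_L(A;\ZZ(q))\longrightarrow \Hc^s(\MM(A);\ZZ)
\]
from \'etale motivic cohomology is an isomorphism for $q<s\le 2q$, and that this range is sharp. For $s=q$ it is surjective and its kernel is generated by symbols of exponentials, which extends the Arens-Royden Theorem to all positive degrees. It follows that $\Hc^s(\MM(A);\ZZ)$ is a functor of the ring $A$ for every $s\neq1$; for even $s$ this is due to Aoki. For $s=1$ we prove that no such functor exists.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that $A$ is a commutative complex Banach algebra with unit, and write $\MM(A)$ for its space of maximal ideals. In 1974 J.~L.\ Taylor asked (Problem~1 of~\cite{Ta1}) whether the integral \v{C}ech cohomology groups of $\MM(A)$ can be described in terms of the structure of $A$. This paper gives such a description in every degree, and decides in which degrees the underlying ring of $A$ is enough.

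The question comes from three classical theorems, for which see~\cite{Ta2}.
\begin{itemize}
\item $\Hc^0(\MM(A);\ZZ)$ is the additive group generated by the idempotents of $A$ (Shilov).
\item $\Hc^1(\MM(A);\ZZ)$ is $A^\times/\exp(A)$ (Arens and Royden).
\item $\Hc^2(\MM(A);\ZZ)$ is the Picard group of $A$ (Forster).
\end{itemize}
The first and third descriptions mention only the ring. The second needs the norm, through the exponential. For arbitrary degrees the following results are known.
\begin{itemize}
\item Taylor~\cite{Ta1} observed that the rational cohomology can be recovered from the topological $K$-theory of $A$, by a theorem of Novodvorskii~\cite{No}.
\item Lupton, Phillips, Schochet and Smith (Theorem~2 of~\cite{LPSS}) obtained a natural isomorphism
\[
\Hc^s(\MM(A);\QQ)\cong\pi_{2n-1-s}(\Lc_n(A))\otimes\QQ\qquad(n>\tfrac12s+1),
\]
where $\Lc_n(A)$ is the space of last columns of invertible $n\times n$ matrices over $A$. This description loses the torsion and depends on the topology of $A$.
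\item Aoki (Theorem~A of~\cite{Ao1}) recently found an integral and purely algebraic description in even degrees: $\Hc^{2q}(\MM(A);\ZZ)$ is the \'etale Chow group $H^{2q}_L(A;\ZZ(q))$.
\end{itemize}

Here $H^s_L(R;\ZZ(q))$ is the \'etale (or Lichtenbaum) motivic cohomology of a commutative $\QQ$-algebra $R$, recalled in Definition~\ref{D:L}. It depends only on the ring $R$. For instance, $H^1_L(R;\ZZ(1))$ is $R^\times$ and $H^2_L(R;\ZZ(1))$ is the Picard group. Units $u_1,\dots,u_q$ of $R$ have a symbol $\{u_1,\dots,u_q\}$ in $H^q_L(R;\ZZ(q))$. For a Banach algebra there is a cycle map to the cohomology of the maximal ideal space (Definition~\ref{D:cycle}). We first determine the range in which this map is an isomorphism.

\begin{introThm}\label{main1}
For every commutative unital Banach algebra $A$ and every $q\ge1$, the cycle map
\[
c\colon H^s_L(A;\ZZ(q))\longrightarrow\Hc^s(\MM(A);\ZZ)
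\]
has the following properties.
\begin{enumerate}
\item It is an isomorphism for $q<s\le2q$.
\item It is surjective for $s=q$, and its kernel is then generated by the symbols $\{e^{a_1},\dots,e^{a_q}\}$ with $a_1,\dots,a_q\in A$.
\end{enumerate}
The range in \textup{(1)} is sharp: if $1\le s\le q$ or $s>2q$, then $c$ fails to be an isomorphism for some $A$.
\end{introThm}

The case $s=2q$ is Aoki's theorem, and the case $s=q=1$ is the Arens-Royden Theorem. Aoki also proved that $c\otimes\QQ$ is surjective for $s=2q-1$, and that $c$ is an isomorphism with finite coefficients. In~\cite{Ao2} he compared the ordinary motivic cohomology of $C(X)$ with the cohomology of $X$ for $s\ge 2q-1$. The first new instance of Part~(1) is
\[
H^3_L(A;\ZZ(2))\cong\Hc^3(\MM(A);\ZZ).
\]

Call a functor on commutative Banach algebras a \emph{ring invariant} if it is naturally isomorphic to the restriction of a functor defined on all commutative rings. Call it a \emph{finitary} ring invariant if the latter functor can be taken to commute with filtered colimits. Aoki's precise form of Taylor's problem (Question~1.6 of~\cite{Ao1}) asks for which $s$ the functor $\Hc^s(\MM(-);\ZZ)$ is a finitary ring invariant. His theorem covers the even values of $s$. Our second main result gives the whole answer.

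\begin{introThm}\label{main2}
If $s\ne1$, then $\Hc^s(\MM(-);\ZZ)$ is a finitary ring invariant, by means of a natural isomorphism
\[
\Hc^s(\MM(A);\ZZ)\cong H^s_L\big(A;\ZZ(\lceil s/2\rceil)\big).
\]
The functor $\Hc^1(\MM(-);\ZZ)$ is not a ring invariant, finitary or otherwise, even when it is regarded as a functor to sets.
\end{introThm}

Thus the use of the exponential in the Arens-Royden Theorem cannot be avoided, and degree one is the only degree in which this happens.

The main step toward Theorem~\ref{main1} is a statement about algebraic $K$-theory. The part of $K_j(A)\otimes\QQ$ of weight greater than $j$ is homotopy invariant, and it agrees with the corresponding part of topological $K$-theory (Proposition~\ref{P:htpy} and Theorem~\ref{T:rat}). For $j=1$ this reflects the classical fact that $SK_1(A)$ is the group of components of $\mathrm{SL}(A)$ (Section~7 of~\cite{Mi}). We prove homotopy invariance by passing to germs of paths, a device familiar from rigidity arguments such as Suslin's~\cite{Su}. The new point is that excision replaces the ring of germs, which is not local, by a local ring, where high weights vanish. The passage from rational and finite coefficients to integral coefficients follows~\cite{Ao1}.

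Section~\ref{S:inv} introduces the algebraic invariants, and Section~\ref{S:Ban} constructs the cycle map and records what was known about it. Section~\ref{S:germs} proves homotopy invariance and the rational comparison. Section~\ref{S:wild}, which is independent of the three before it, builds a discontinuous ring homomorphism that obstructs any description in degree one. In Section~\ref{S:concl} we prove Theorems~\ref{main1} and~\ref{main2} and return to the spaces studied in~\cite{LPSS}.

From here on, rings are commutative and unital, and Banach algebras are commutative, unital and complex. Naturality in a Banach algebra refers to continuous unital $\CC$-algebra homomorphisms. A \emph{ring homomorphism} is unital, but need be neither continuous nor $\CC$-linear. If $J$ is an ideal in a $\CC$-algebra, then $J^+=\CC\oplus J$ is its unitization. Complexes are graded cohomologically and are taken in the derived $\infty$-category, so that fibres and cones are functorial. For a compact Hausdorff space $X$, the complex $R\Gamma(X;G)$ of sheaf cohomology computes $\Hc^*(X;G)$. We use that $R\Gamma(X;\ZZ)\otimes^{L}G\simeq R\Gamma(X;G)$, and the continuity and strong excision properties of \v{C}ech cohomology (Chapter~X of~\cite{ES}).

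\section{The Invariants}\label{S:inv}

This section is algebraic and contains no new results. The first definition is Definition~1.8 of~\cite{Ao1}.

\begin{Def}\label{D:L}
For a smooth $\QQ$-algebra $S$ and $q\ge0$, let $\ZZ(q)^{\et}(S)$ be the \'etale hypercohomology complex of $\Spec(S)$ with coefficients in the motivic complex of weight $q$. For an arbitrary $\QQ$-algebra $R$, set
\[
\ZZ(q)^L(R)=\operatorname*{hocolim}_{S\to R}\ZZ(q)^{\et}(S)
\quad\text{and}\quad
\QQ(q)(R)=\ZZ(q)^L(R)\otimes\QQ,
\]
where the colimit runs over smooth $\QQ$-algebras mapping to $R$. The cohomology groups of these complexes are written $H^s_L(R;\ZZ(q))$ and $H^s(R;\QQ(q))$. For an ideal $J\subset R$, we write $H^s(R,J;\QQ(q))$ for the cohomology of the fibre of $\QQ(q)(R)\to\QQ(q)(R/J)$.
\end{Def}

\begin{Ntn}
Units $u_1,\dots,u_q$ of $R$ determine a map $\QQ[t_1^{\pm1},\dots,t_q^{\pm1}]\to R$. The image of the product of the classes of $t_1,\dots,t_q$ is the \emph{symbol} $\{u_1,\dots,u_q\}\in H^q_L(R;\ZZ(q))$. It is natural in $R$, and it takes products to sums in each variable.
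\end{Ntn}

\begin{Thm}\label{T:facts}
These complexes have the following properties, for all $\QQ$-algebras $R$.
\begin{enumerate}
\item The functor $\ZZ(q)^L$ commutes with filtered colimits.
\item For each prime $p$, there is a natural equivalence
\[
\ZZ(q)^L(R)\otimes^L\ZZ/p\simeq R\Gamma_{\et}(\Spec(R);\mu_p^{\otimes q}).
\]
\item The connective $K$-theory spectrum has a natural rational splitting
\[
K^{\mathrm{cn}}(R)\otimes\QQ\simeq\bigoplus_{q\ge0}\QQ(q)(R)[2q].
\]
\item If $R$ is local, then $H^s(R;\QQ(q))=0$ for $s>q$, and $H^q(R;\QQ(q))$ is spanned by symbols.
\end{enumerate}
\end{Thm}

\begin{proof}
Part~(1) holds because smooth algebras are finitely presented. Part~(2) is Proposition~4.1 of~\cite{Ao1}. By Proposition~3.1 of~\cite{Ao1}, $\QQ(q)(R)$ is the rationalization of the lisse motivic cohomology of Section~3.2 of~\cite{EM}. For Part~(3), see that section and Section~7.1 of~\cite{BEM}; the splitting is extended from smooth algebras by the theorem of Bhatt and Lurie (Example~A.0.6 of~\cite{EHKSY}). Part~(4) is contained in the two theorems of Section~1.3 of~\cite{EM}. In the language of $K$-theory it goes back to Soul\'e~\cite{So} and to Nesterenko and Suslin~\cite{NS}.
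\end{proof}

By Part~(3), $H^s(R;\QQ(q))=0$ for $s>2q$, and $\QQ(q)$ preserves finite products. For $j\ge0$, the group $H^{2q-j}(R;\QQ(q))$ is the weight $q$ summand of $K_j(R)\otimes\QQ$, which we denote by $K_j(R)^{(q)}$.

\begin{Def}
An ideal $J$ has the \emph{triple factorization property} if for any $a_1,\dots,a_m\in J$ there are $b_1,\dots,b_m,x,y\in J$ such that $a_i=b_ixy$ for all $i$, and such that $x$ and $xy$ have the same annihilator in $J$.
\end{Def}

\begin{Thm}[Suslin and Wodzicki]\label{T:SW}
Let $J$ be an ideal with the triple factorization property in a $\CC$-algebra $R$. Then $J^+\to R$ induces isomorphisms
\[
H^s(J^+,J;\QQ(q))\cong H^s(R,J;\QQ(q))\qquad(s\le2q).
\]
\end{Thm}

\begin{proof}
By Theorem~C of~\cite{SW}, $J$ satisfies excision in algebraic $K$-theory. Hence $K_j(J^+,J)\to K_j(R,J)$ is bijective for $j\ge0$. By Theorem~\ref{T:facts}(3), the map in the statement is a direct summand of the rationalization of this map for $j=2q-s$.
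\end{proof}

\section{Banach Algebras and the Cycle Map}\label{S:Ban}

The next definition is Definition~2.10 of~\cite{Ao1}. We identify the Tate twist $(2\pi i)^q\ZZ$ with $\ZZ$.

\begin{Def}\label{D:cycle}
Let $A$ be a Banach algebra and put $X=\MM(A)$. A map $S\to A$ from a smooth $\QQ$-algebra gives a continuous map $X\to\Spec(S)(\CC)$. Betti realization followed by pullback gives $\ZZ(q)^{\et}(S)\to R\Gamma(X;\ZZ)$. The colimit of these maps is the \emph{cycle map}
\[
c\colon\ZZ(q)^L(A)\longrightarrow R\Gamma(X;\ZZ).
\]
It is natural in $A$. We write $c_\QQ$ for its rationalization and $E_q(A)$ for its cone.
\end{Def}

We need two known facts about $c$. The first is Theorem~D of~\cite{Ao1}. We include a short derivation from theorems of Gabber and Benoist.

\begin{Thm}[Aoki]\label{T:modp}
For every Banach algebra $A$ and every prime $p$, the map $c\otimes^L\ZZ/p$ is an equivalence. Consequently $E_q(A)$ has uniquely divisible cohomology, and is naturally equivalent to the cone of $c_\QQ$.
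\end{Thm}

\begin{proof}
Under Theorem~\ref{T:facts}(2), the reduction of $c$ is the change of topology map. So we must show that $H^*_{\et}(\Spec(A);\ZZ/p)\to\Hc^*(X;\ZZ/p)$ is bijective.

For a finite subset $a\subset A$, let $X_a\subset\CC^a$ be the polynomially convex hull of the joint spectrum of $a$, and let $\cO(X_a)$ be the ring of germs of holomorphic functions along $X_a$. A point of $\varprojlim X_a$ is a function $A\to\CC$ that preserves all polynomial relations. Hence $\varprojlim X_a=X$. Holomorphic functional calculus gives a surjection from $R=\varinjlim\cO(X_a)$ onto $A$. Let $I$ be its kernel.

An element $g\in I$ vanishes on $X$. By compactness, for any $\varepsilon>0$ we have $|g|<\varepsilon$ on $X_a$ once $a$ is large enough. In particular $1+I\subset R^\times$. By the implicit function theorem, the polynomial $T^d(T-1)+w_dT^d+\dots+w_0$ has a root $1+\sum_iw_ih_i(w)$, with the $h_i$ holomorphic near $w=0$. We may substitute elements of $I$ for the $w_i$, and we obtain a root in $1+I$. So $(R,I)$ is a henselian pair (Tag~09XI of~\cite{St}). By Gabber's theorem~\cite{Ga}, $R$ and $A$ have the same \'etale cohomology with coefficients in $\ZZ/p$.

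Benoist's comparison theorem for Stein compact sets~\cite{Be} shows that
\[
H^*_{\et}(\Spec(\cO(X_a));\ZZ/p)\longrightarrow\Hc^*(X_a;\ZZ/p)
\]
is bijective for each $a$. Now take the colimit over $a$.
\end{proof}

The second fact is Theorem~B of~\cite{Ao1}, and in essence was pointed out by Taylor~\cite{Ta1}. It combines the isomorphism $K_0(A)\cong K^0(\MM(A))$ of~\cite{No} with the Chern character.

\begin{Thm}[Novodvorskii, Taylor]\label{T:base}
For every Banach algebra $A$ and every $q\ge0$, the map $c_\QQ\colon H^{2q}(A;\QQ(q))\to\Hc^{2q}(\MM(A);\QQ)$ is bijective. \qed
\end{Thm}

\section{Germs, Paths, and Rational $K$-Theory}\label{S:germs}

Throughout this section we fix $q\ge1$. Given a Banach algebra $A$, we set $X=\MM(A)$.

\begin{Ntn}\label{N:paths}
For a compact interval $I$, the Banach algebra $C(I,A)$ has maximal ideal space $X\times I$. Put $P=C([0,1],A)$, and let $J\subset P$ be the ideal of functions vanishing at $0$ and $1$. Thus $P/J=A\times A$. If $\xi$ is a cohomology class of $P$, then $\xi(t)$ denotes its image under evaluation at $t$.

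For a given $t_0\in[0,1]$, let $\cR=\varinjlim C(I,A)$ be the ring of germs at $t_0$. Here $I$ runs over the compact intervals that are neighborhoods of $t_0$ in $[0,1]$. Let $\cJ\subset\cR$ be the ideal of germs vanishing at $t_0$. The constant germs split the map $\cR\to\cR/\cJ=A$.

Finally, let $\Exp_q(A)\subset H^q_L(A;\ZZ(q))$ be the subgroup generated by the symbols $\{e^{a_1},\dots,e^{a_q}\}$ with $a_i\in A$.
\end{Ntn}

\begin{Lem}\label{L:TF}
The ideals $J$ and $\cJ$ have the triple factorization property. The ring $\cJ^+$ is local, and each of its units has the form $e^\mu e^y$ with $\mu\in\CC$ and $y\in\cJ$.
\end{Lem}

\begin{proof}
Given $a_1,\dots,a_m$ in either ideal, put $\varphi(t)=\max_i\|a_i(t)\|$. Let $x=y=\varphi^{1/4}\cdot1_A$. Let $b_i=\varphi^{-1/2}a_i$ where $\varphi\ne0$, and $b_i=0$ elsewhere. Since $\|b_i\|\le\varphi^{1/2}$, the $b_i$ are continuous and lie in the ideal, and $a_i=b_ixy$. The functions $x$ and $xy$ are scalar valued and have the same zero set, so they have the same annihilator.

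Now let $\lambda\in\CC^\times$ and $a\in\cJ$. The series for $\log(1+a/\lambda)$ converges uniformly near $t_0$ to an element $y\in\cJ$, and $\lambda+a=\lambda e^y$. So the elements of $\cJ^+$ outside $\cJ$ are units of the stated form.
\end{proof}

\begin{Lem}\label{L:germ}
Let $V^s$ be the kernel of $H^s_L(\cR;\ZZ(q))\to H^s_L(A;\ZZ(q))$.
\begin{enumerate}
\item If $q<s\le2q$, then $V^s=0$.
\item The group $V^q$ is generated by symbols $\{e^{x_1},\dots,e^{x_q}\}$ with $x_i\in\cR$.
\end{enumerate}
\end{Lem}

\begin{proof}
Because $\cR\to A$ is split, $V^s$ is the cohomology in degree $s$ of the fibre of $\ZZ(q)^L(\cR)\to\ZZ(q)^L(A)$. By Theorems~\ref{T:facts}(1) and~\ref{T:modp}, the reduction of this map modulo a prime $p$ is
\[
\varinjlim_I R\Gamma(X\times I;\ZZ/p)\longrightarrow R\Gamma(X;\ZZ/p),
\]
which is an equivalence. So $V^s$ is a rational vector space, and $V^s=H^s(\cR,\cJ;\QQ(q))$. For $s\le 2q$, Lemma~\ref{L:TF} and Theorem~\ref{T:SW} now give
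\[
V^s\cong H^s(\cJ^+,\cJ;\QQ(q))=\ker\big(H^s(\cJ^+;\QQ(q))\to H^s(\CC;\QQ(q))\big).
\]
Since $\cJ^+$ is local, Part~(1) follows from Theorem~\ref{T:facts}(4).

By the same theorem and Lemma~\ref{L:TF}, the space $H^q(\cJ^+;\QQ(q))$ is spanned by symbols $\{e^{x_1},\dots,e^{x_q}\}$ in which each $x_i$ lies in $\CC$ or in $\cJ$. Those with all $x_i\in\CC$ come from $H^q(\CC;\QQ(q))$. The others map to zero there, and so they span the kernel. These other symbols, taken in $H^q_L(\cR;\ZZ(q))$, therefore generate a subgroup of $V^q$ that spans $V^q$ over $\QQ$. The subgroup is divisible, because $x_1$ may be replaced by $x_1/m$. Hence it is all of $V^q$.
\end{proof}

\begin{Pro}\label{P:htpy}
Let $\xi\in H^s_L(P;\ZZ(q))$.
\begin{enumerate}
\item If $q<s\le2q$, then $\xi(1)=\xi(0)$. Moreover, in this range evaluation at any $t$ is an isomorphism $H^s_L(P;\ZZ(q))\to H^s_L(A;\ZZ(q))$.
\item If $s=q$, then $\xi(1)-\xi(0)\in\Exp_q(A)$.
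\end{enumerate}
\end{Pro}

\begin{proof}
Fix $t_0$, and regard $\xi(t_0)$ as a class of $P$ by means of the constant functions. The image of $\xi-\xi(t_0)$ in $H^s_L(\cR;\ZZ(q))$ lies in $V^s$. By Lemma~\ref{L:germ}, this image is zero in case~(1), and is a finite integral combination of symbols of exponentials in case~(2). By Theorem~\ref{T:facts}(1), the same relation already holds over $C(I,A)$ for some neighborhood $I$ of $t_0$. Evaluate it at $t\in I$. We find that $\xi(t)$ is a locally constant function of $t$ in case~(1), and is locally constant modulo $\Exp_q(A)$ in case~(2). Since $[0,1]$ is connected, both claims about $\xi(1)$ and $\xi(0)$ follow.

The first claim holds for every Banach algebra. So homotopic homomorphisms of Banach algebras induce the same map on $H^s_L(-;\ZZ(q))$ when $q<s\le2q$. Evaluation at $t$ and the inclusion of the constants are mutually inverse up to homotopy, which gives the rest of~(1).
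\end{proof}

By naturality, $c_\QQ$ induces relative cycle maps
\[
c_{\mathrm{rel}}\colon H^s(P,J;\QQ(q))\longrightarrow\Hc^s(X\times[0,1],X\times\{0,1\};\QQ),
\]
compatible with the long exact sequences.

\begin{Lem}\label{L:rel}
Let $s\le2q$. If $c_\QQ$ is injective (respectively, surjective) in degree $s$ for the Banach algebra $J^+$, then so is $c_{\mathrm{rel}}$.
\end{Lem}

\begin{proof}
The space $\MM(J^+)$ is obtained from $X\times[0,1]$ by collapsing $X\times\{0,1\}$ to a point $\infty$. In the commutative square
\[
\begin{CD}
H^s(J^+,J;\QQ(q)) @>>> H^s(P,J;\QQ(q))\\
@VVV @VV{c_{\mathrm{rel}}}V\\
\Hc^s(\MM(J^+),\infty;\QQ) @>>> \Hc^s(X\times[0,1],X\times\{0,1\};\QQ)
\end{CD}
\]
the top map is bijective by Lemma~\ref{L:TF} and Theorem~\ref{T:SW}. The bottom map is bijective by strong excision. Since $J^+\to\CC$ is split, the left map is a direct summand of $c_\QQ$ for $J^+$.
\end{proof}

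\begin{Thm}\label{T:rat}
For every Banach algebra $A$, the map
\[
c_\QQ\colon H^s(A;\QQ(q))\longrightarrow\Hc^s(\MM(A);\QQ)
\]
is bijective for $q<s\le2q$ and surjective for $s=q$. Equivalently, the map $K_j(A)^{(q)}\to\Hc^{2q-j}(\MM(A);\QQ)$ is bijective for $0\le j<q$ and surjective for $j=q$.
\end{Thm}

\begin{proof}
We use descending induction on $s$, for all $A$ at once. Theorem~\ref{T:base} is the case $s=2q$. Let $q\le s<2q$, and assume bijectivity in degree $s+1$. Omitting the coefficients $\QQ(q)$, we have an exact sequence
\[
H^s(P)\to H^s(A)^2\overset{\partial}{\longrightarrow}H^{s+1}(P,J)\to H^{s+1}(P)\to H^{s+1}(A)^2 .
\]
The last map is injective by Proposition~\ref{P:htpy}(1), so $\partial$ is surjective. The image of the first map contains the diagonal, because of the constant functions. If $s>q$, the image equals the diagonal, again by Proposition~\ref{P:htpy}(1). Therefore the map $\delta(x)=\partial(0,x)$ from $H^s(A)$ to $H^{s+1}(P,J)$ is surjective, and is bijective if $s>q$.

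The same formula in \v{C}ech cohomology defines the suspension isomorphism, and the square
\[
\begin{CD}
H^s(A;\QQ(q)) @>{\delta}>> H^{s+1}(P,J;\QQ(q))\\
@V{c_\QQ}VV @VV{c_{\mathrm{rel}}}V\\
\Hc^s(X;\QQ) @>{\cong}>> \Hc^{s+1}(X\times[0,1],X\times\{0,1\};\QQ)
\end{CD}
\]
commutes. The right map is bijective, by Lemma~\ref{L:rel} and the inductive hypothesis for $J^+$. So the left map is surjective, and is bijective if $s>q$.
\end{proof}

\section{A Discontinuous Ring Homomorphism}\label{S:wild}

We now turn to degree one. Our aim is to approximate the restriction map from an annulus algebra to the circle by ring homomorphisms that factor through the field $\CC$. Building discontinuous homomorphisms by induction over a transcendence basis is an old idea; see, for example,~\cite{DE}. The version given here does not use the continuum hypothesis. We write $\cc$ for the cardinality of $\CC$.

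\begin{Ntn}
Let $B$ be the Banach algebra of continuous functions on the annulus $\frac12\le|z|\le2$ that are holomorphic in its interior. Then $\MM(B)$ is this annulus, and $B$ is an integral domain of cardinality $\cc$. Let $M$ be its field of fractions. Choose a transcendence basis $T\subset B$ of $M$ over $\QQ$, and put $L=\QQ(T)$.

For $k\ge2$, let $S_k$ be the circle $|z|=1+\frac1k$, and let $S_\infty$ be the unit circle. Put
\[
W_k=\big(1,1+\tfrac1k\big]\cup\bigcup_{l\ge k}S_l\subset\CC
\quad\text{and}\quad
\rho(z)=|z|-1 .
\]
Each $W_k$ is connected. In this section a \emph{germ} is an element of $\varinjlim_kC(W_k)$. A germ $f$ is \emph{moderate} if for some $N$ we have $|f|\le\rho^{-N}$ on some $W_k$. It is \emph{negligible} if for every $N$ we have $|f|\le\rho^N$ on some $W_k$.
\end{Ntn}

The negligible germs form an ideal in the ring of moderate germs. Every $f\in M$ defines a moderate germ. Indeed, $f$ is meromorphic near $S_\infty$, and $|z-\zeta|\ge\rho(z)$ for each pole $\zeta\in S_\infty$. If $f\ne0$, the same applies to $1/f$. In that case $f$ is not negligible, and any germ that differs from $f$ by a negligible germ has a moderate inverse.

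By an \emph{analytic arc} we mean the image of a real analytic map $[0,1]\to\CC$.

\begin{Lem}\label{L:arcs}
The plane $\CC$ is not a union of fewer than $\cc$ analytic arcs.
\end{Lem}

\begin{proof}
The real part of an analytic parametrization is either constant or has finite fibres. Given fewer than $\cc$ arcs, choose a vertical line that contains none of them. Each arc meets this line in a finite set, so the arcs cannot cover it.
\end{proof}

\begin{Lem}\label{L:generic}
There is a ring homomorphism $L\to C(W_2)$, written $f\mapsto\tilde f$, such that $\tilde f-f$ is negligible for all $f\in L$.
\end{Lem}

\begin{proof}
Put $\epsilon(z)=\exp(-1/\rho(z))$. We choose constants $\lambda_t\in\CC$ so that the functions $\tilde t=t+\lambda_t\epsilon$, for $t\in T$, have algebraically independent values over $\QQ$ at every point of $W_2$.

Well order $T$ so that every element has fewer than $\cc$ predecessors. Suppose that $\lambda_u$ has been chosen for $u<t$, and let $L_t$ be the field generated by these $u$. Nonzero polynomials in the functions $\tilde u$ vanish nowhere, so $u\mapsto\tilde u$ defines a ring homomorphism $L_t\to C(W_2)$. The set $W_2$ is a countable union of compact intervals and circles. Along the usual parametrization $\gamma\colon[0,1]\to W_2$ of each of these, the functions $t$, $\epsilon$ and $\tilde f$ for $f\in L_t$ are real analytic.

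Let $Q$ be a monic irreducible polynomial over $L_t$, and let $\tilde Q_z$ be obtained by applying $f\mapsto\tilde f(z)$ to its coefficients. The discriminant of $Q$ is a unit of $L_t$, so $\tilde Q_z$ has simple roots for every $z$. The roots of $\tilde Q_{\gamma(\tau)}$ are therefore given by finitely many real analytic functions $w(\tau)$ on $[0,1]$. We need only choose $\lambda_t$ outside all the analytic arcs
\[
\tau\longmapsto\frac{w(\tau)-t(\gamma(\tau))}{\epsilon(\gamma(\tau))}.
\]
As $Q$, $\gamma$ and $w$ vary there are fewer than $\cc$ of these, so Lemma~\ref{L:arcs} allows the choice. This completes the induction, and we obtain a homomorphism $L\to C(W_2)$.

If $f$ is a polynomial in the elements of $T$, then $\tilde f-f$ is a bounded multiple of $\epsilon$, and hence is negligible. For polynomials $f$ and $g\ne0$, the germ
\[
\frac{\tilde f}{\tilde g}-\frac fg=\frac{(\tilde f-f)g-f(\tilde g-g)}{g\tilde g}
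\]
is negligible, because $1/g$ and $1/\tilde g$ are moderate.
\end{proof}

\begin{Lem}\label{L:extend}
There are subfields $L\subset M_2\subset M_3\subset\cdots$ with union $M$, and ring homomorphisms $\theta_k\colon M_k\to C(W_k)$, such that for each $a\in B$
\[
\lim_{k\to\infty}\ \sup_{z\in S_k}|\theta_k(a)(z)-a(z)|=0 .
\]
\end{Lem}

\begin{proof}
Regard $C(W_k)$ as an $L$-algebra by $f\mapsto\tilde f$, and let $\cA_k$ be the subring of elements algebraic over $L$. We claim that $\cA_k$ is a field. If $h\in\cA_k$, then $h$ is annihilated by a product of powers of distinct monic irreducible polynomials $Q_i$ over $L$. The zero sets of the functions $Q_i(h)$ are closed and cover $W_k$. They are disjoint, because the $Q_i$ are coprime. As $W_k$ is connected, some $Q_i(h)$ vanishes identically. So $L[h]$ is a field, which proves the claim.

The restriction maps $\cA_k\to\cA_{k+1}$ are therefore injective. Their union $\cA$ is a field of germs, algebraic over $L$. Let $\cA'$ consist of those $h\in\cA$ for which $h-a$ is negligible for some $a\in M$. The element $a$ is unique, $\cA'$ is an $L$-subalgebra of $\cA$, and $\kappa(h)=a$ defines a homomorphism of $L$-algebras $\kappa\colon\cA'\to M$. Being algebraic over $L$, the domain $\cA'$ is a field, so $\kappa$ is injective.

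We show that $\kappa$ is surjective. Let $a\in M$ have minimal polynomial $Q$ over $L$, of degree $d$. On $W_k$, for $k$ large, write
\[
\tilde Q_z(a(z)+w)=b_0(z)+b_1(z)w+\dots+b_d(z)w^d .
\]
All the $b_i$ are moderate. Up to negligible germs, $b_0$ is $Q(a)=0$ and $b_1$ is $Q'(a)$, which is a nonzero element of $M$. Hence $b_0$ is negligible and $1/b_1$ is moderate. Choose $N\ge 0$ and then $k\ge4$ so that on $W_k$ we have
\[
|b_i/b_1|\le\rho^{-N}\quad(2\le i\le d)
\qquad\text{and}\qquad
|b_0/b_1|<\tfrac12\rho^{N+1}.
\]
For $|w|\le\rho^{N+1}$ it follows that
\[
\sum_{i\ge2}|b_i/b_1|\,|w|^i\le2\rho^{-N}|w|^2\le\tfrac12|w| .
\]
By Rouch\'e's Theorem, $\sum_ib_i(z)w^i$ has exactly one zero $w(z)$ in the disc $|w|<\rho(z)^{N+1}$, and none on its boundary. This zero depends continuously on $z$. The last estimate gives $|w(z)|\le2|b_0(z)/b_1(z)|$, so $w(z)$ is negligible. Thus $a+w\in\cA'$ and $\kappa(a+w)=a$.

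Now put $M_k=\kappa(\cA'\cap\cA_k)$, and let $\theta_k\colon M_k\to\cA_k$ be the restriction of $\kappa^{-1}$. The required limit holds because $\kappa^{-1}(a)-a$ is negligible.
\end{proof}

\begin{Pro}\label{P:wild}
There are a compact Hausdorff space $Y$, a continuous map $\pi\colon Y\to\MM(B)$, and a ring homomorphism $\psi\colon B\to C(Y)$ with the following properties.
\begin{enumerate}
\item As a set, $Y$ is the disjoint union of the circle $S_\infty$ and compact open subsets $Y_2,Y_3,\dots$. The map $\pi$ is the inclusion on $S_\infty$ and sends $Y_k$ to $S_k$.
\item For $a\in B$, we have $\psi(a)|_{S_\infty}=a|_{S_\infty}$.
\item For each $k$, the map $a\mapsto\psi(a)|_{Y_k}$ is a composite of ring homomorphisms $B\to\CC\to C(Y_k)$.
\item For each $k$ and each abelian group $G$, the kernel of $\Hc^1(S_k;G)\to\Hc^1(Y_k;G)$ is a torsion group.
\end{enumerate}
\end{Pro}

\begin{proof}
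Let $\Omega$ be an algebraic closure of $M$. Let $Y_k\subset S_k\times\CC^\Omega$ be the set of pairs $(z,\sigma)$ in which $\sigma\colon\Omega\to\CC$ is a ring homomorphism with $\sigma(a)=\theta_k(a)(z)$ for $a\in M_k$. Let $\pi_k\colon Y_k\to S_k$ be the projection.

The field $\Omega$ is algebraic over $M_k$. So $Y_k$ is the inverse limit of the spaces defined in the same way for the finite extensions of $M_k$ in $\Omega$. By the primitive element theorem, each of those is the space of roots of a monic polynomial over $C(S_k)$ with nowhere vanishing discriminant. It is thus a finite covering space of $S_k$ of positive degree. Hence $Y_k$ is compact. A class on $S_k$ that vanishes on $Y_k$ vanishes on one of these coverings, and by transfer it is killed by the degree. This proves~(4).

Define $\psi_k\colon\Omega\to C(Y_k)$ by $\psi_k(b)(z,\sigma)=\sigma(b)$. The field $\Omega$ is algebraically closed, of characteristic zero and of cardinality $\cc$, so it is isomorphic to $\CC$. Therefore $\psi_k|_B$ factors as in~(3).

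Let $D$ be the one point compactification of $\coprod_kY_k$, and let $Y$ be the closed subspace
\[
\big(S_\infty\times\{\infty\}\big)\cup\bigcup_{k\ge2}\{(\pi_k(y),y)\colon y\in Y_k\}
\]
of $\MM(B)\times D$. With $\pi$ the first projection, (1) is clear. Let $\psi(a)$ equal $\psi_k(a)$ on $Y_k$ and equal $a$ on $S_\infty$. Only the continuity of $\psi(a)$ remains to be checked. For large $k$ we have $a\in M_k$, and then $\psi_k(a)=\theta_k(a)\circ\pi_k$. By Lemma~\ref{L:extend}, the supremum of $|\psi(a)-a\circ\pi|$ on $Y_k$ tends to zero. So $\psi(a)-a\circ\pi$ is the pullback of a continuous function on $D$.
\end{proof}

\begin{Thm}\label{T:obstruction}
Let $G$ be an abelian group, and let $F$ be a functor from rings to sets such that $F(\CC)$ has one element. Suppose given maps $\eta_A\colon F(A)\to\Hc^1(\MM(A);G)$, natural in the Banach algebra $A$. Then $\eta_B(x)-\eta_B(x')$ has finite order for all $x,x'\in F(B)$.
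\end{Thm}

\begin{proof}
Put $u=\eta_B(x)-\eta_B(x')$, and define a class in $\Hc^1(Y;G)$ by
\[
v=\eta_{C(Y)}\big(F(\psi)(x)\big)-\eta_{C(Y)}\big(F(\psi)(x')\big).
\]
The restriction maps from $C(Y)$ to $C(S_\infty)$ and to $C(Y_k)$ are homomorphisms of Banach algebras, so they commute with $\eta$. By Proposition~\ref{P:wild}(2), the composite $B\to C(Y)\to C(S_\infty)$ is also such a homomorphism. Hence $v$ and $\pi^*u$ agree on $S_\infty$. The circle $S_\infty$ is the intersection of the compact sets $S_\infty\cup\bigcup_{k\ge l}Y_k$. By continuity of \v{C}ech cohomology, $v$ and $\pi^*u$ agree on $Y_k$ for large $k$.

On the other hand, by Proposition~\ref{P:wild}(3), the map $F(B)\to F(C(Y_k))$ factors through the one element set $F(\CC)$. So $v$ vanishes on every $Y_k$. Thus $\pi^*u$ vanishes on $Y_k$ for large $k$, and $u|_{S_k}$ has finite order by Proposition~\ref{P:wild}(4). Since $S_k$ is a deformation retract of $\MM(B)$, the class $u$ has finite order.
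\end{proof}

\section{Conclusion: Passage to Integral Coefficients}\label{S:concl}

We first restate the rational comparison in terms of the cone $E_q(A)$.

\begin{Pro}\label{P:cone}
For every Banach algebra $A$ and every $q\ge0$, we have $H^s(E_q(A))=0$ for $q\le s\le2q$. Also $H^{-1}(E_0(A))=0$.
\end{Pro}

\begin{proof}
By Theorem~\ref{T:modp}, $E_q(A)$ is the cone of $c_\QQ$. So $H^s(E_q(A))$ vanishes exactly when $c_\QQ$ is surjective in degree $s$ and injective in degree $s+1$. Now apply Theorems~\ref{T:base} and~\ref{T:rat}. The two extreme cases are automatic: the source of $c_\QQ$ is zero in degree $2q+1$, and its target is zero in degree $-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Put $X=\MM(A)$ and $E=E_q$. Part~(1), and the surjectivity in Part~(2), follow from Proposition~\ref{P:cone} and the exact sequence
\[
H^{s-1}(E(A))\overset{\beta}{\longrightarrow}H^s_L(A;\ZZ(q))\overset{c}{\longrightarrow}\Hc^s(X;\ZZ)\longrightarrow H^s(E(A)).
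\]

We next identify the kernel of $c$ in degree $q$, using Notation~\ref{N:paths}. Given $a_1,\dots,a_q\in A$, the class $\xi=\{e^{ta_1},e^{a_2},\dots,e^{a_q}\}$ of $P$ satisfies $\xi(0)=0$. The class $c(\xi)$ on $X\times[0,1]$ has the same restriction to both ends, so $c(\xi(1))=0$. Thus $\Exp_q(A)\subset\ker(c)$.

For the reverse inclusion, let $E'$ be the fibre of $E(P)\to E(A\times A)$. By Theorem~\ref{T:modp}, $E'$ is the cone of the map of complexes inducing $c_{\mathrm{rel}}$, and $E(A\times A)\simeq E(A)\times E(A)$. By Lemma~\ref{L:rel} and Theorem~\ref{T:rat}, $c_{\mathrm{rel}}$ is surjective in degree $q$ and injective in degree $q+1$. Hence $H^q(E')=0$, and evaluation at the endpoints gives a surjection
\[
H^{q-1}(E(P))\longrightarrow H^{q-1}(E(A))\oplus H^{q-1}(E(A)).
\]
Let $x\in\ker(c)$, and write $x=\beta(y)$. Choose $\omega\in H^{q-1}(E(P))$ with image $(0,y)$. The class $\xi=\beta(\omega)\in H^q_L(P;\ZZ(q))$ has $\xi(0)=0$ and $\xi(1)=x$. By Proposition~\ref{P:htpy}(2), $x\in\Exp_q(A)$.

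It remains to prove sharpness. If $s>2q$, then $H^s_L(A;\ZZ(q))$ is a torsion group by Theorem~\ref{T:facts}(3). So $c$ is not surjective when $A$ is the algebra of continuous functions on the $s$-sphere.

If $1\le s\le q$, take $A=\CC$. The target of $c$ is zero, so it suffices to show that $H^s(\CC;\QQ(q))\neq0$. Fields of characteristic zero are filtered colimits of smooth $\QQ$-algebras, so for them our rational groups are classical motivic cohomology. Put $r=q-s+1\ge1$. There is a nonzero class $x\in H^1(\QQ(i);\QQ(r))$; this is clear for $r=1$, and follows from Borel's calculation~\cite{Bo} for $r>1$. Choose algebraically independent $t_1,\dots,t_{s-1}\in\CC$. The product
\[
x\cdot\{t_1,\dots,t_{s-1}\}\in H^s\big(\QQ(i)(t_1,\dots,t_{s-1});\QQ(q)\big)
\]
is nonzero, since its iterated residue is $\pm x$. It remains nonzero over $\CC$. Indeed, $\CC$ is a filtered colimit of smooth algebras over the smaller field, and restriction to a closed point followed by transfer shows that pullback to each of them is rationally injective.
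\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $s\ne1$ and $q=\lceil s/2\rceil$. If $s\ge2$, then $q<s\le2q$, so $c$ is an isomorphism in degree $s$ by Theorem~\ref{main1}. For $s=0$ the same follows from Proposition~\ref{P:cone}. The functor $R\mapsto H^s_L(R\otimes\QQ;\ZZ(q))$ is defined on all rings, and it commutes with filtered colimits by Theorem~\ref{T:facts}(1).

Now suppose that a functor $F$ from rings to sets admits natural bijections $F(A)\to\Hc^1(\MM(A);\ZZ)$. Then $F(\CC)$ has one element, so Theorem~\ref{T:obstruction} applies. It shows that $\Hc^1(\MM(B);\ZZ)\cong\ZZ$ is a torsion group, which is absurd.
\end{proof}

The same arguments settle the question for all coefficient groups.

\begin{Cor}\label{C:coeff}
For an abelian group $G$, the functor $\Hc^s(\MM(-);G)$ is a ring invariant if and only if $s\ne1$ or $G$ is a torsion group. In those cases it is a finitary ring invariant.
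\end{Cor}

\begin{proof}
Put $q=\lceil s/2\rceil$. The cohomology of $E_q(A)$ is flat, so the cone of $c\otimes^LG$ has cohomology $H^*(E_q(A))\otimes G$. This vanishes in all degrees if $G$ is torsion. It vanishes in degrees $s-1$ and $s$ if $s\ne1$, by Proposition~\ref{P:cone}. In either case $\Hc^s(\MM(A);G)\cong H^s(\ZZ(q)^L(A)\otimes^LG)$. If $s=1$ and $G$ is not torsion, apply Theorem~\ref{T:obstruction}.
\end{proof}

We end by deciding how much of the rational homotopy computed in~\cite{LPSS} is determined functorially by the ring. We use Theorem~2 of that paper, quoted in the introduction. We also use its Theorem~1, which gives natural isomorphisms
\begin{equation}\label{E:GL}
\pi_k(\GL_n(A))\otimes\QQ\cong\bigoplus_{j=1}^n\Hc^{2j-1-k}(\MM(A);\QQ)\qquad(k\ge1).
\end{equation}

\begin{Cor}
Let $n\ge1$.
\begin{enumerate}
\item If $q<s\le2q$ and $n>\frac12s+1$, then there is a natural isomorphism
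\[
\pi_{2n-1-s}(\Lc_n(A))\otimes\QQ\cong K_{2q-s}(A)^{(q)}.
\]
\item For $k\ge1$, the functor $A\mapsto\pi_k(\GL_n(A))\otimes\QQ$ is a ring invariant if and only if $k$ is odd or $k\ge2n$.
\end{enumerate}
\end{Cor}

\begin{proof}
Part~(1) follows from Theorem~\ref{T:rat}. If $k$ is odd or $k\ge2n$, then degree one does not occur in~\eqref{E:GL}, and Corollary~\ref{C:coeff} applies to each summand. Otherwise $k$ is even and at most $2n-2$. The functor then vanishes on $\CC$, and it maps naturally onto the summand $\Hc^1(\MM(A);\QQ)$ with $j=\frac12k+1$. By Theorem~\ref{T:obstruction}, it is not a ring invariant.
\end{proof}

\end{document}
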